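\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Ss}{\mathcal S}
\newcommand{\J}{\mathcal J}
\newcommand{\I}{\mathcal I}
\newcommand{\Ll}{\mathcal L}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Optimal Mean-Field Estimates and the Lenard--Balescu Correction\\ for Two-Dimensional Coulomb Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ Newtonian particles on the two-dimensional torus with repulsive Coulomb interaction, without cut-off and without noise. Convergence to the Vlasov--Poisson equation was obtained only recently, and the rate of convergence of the marginals was left open. We prove that on every bounded time interval the marginals converge weakly at the optimal rate $\mathcal O(N^{-1})$, and we identify the term of order $N^{-1}$. The relative entropy of the full $N$-particle law stays bounded, and the fluctuations converge as processes. For stable homogeneous data, the correction is given by the Lenard--Balescu operator on times $1\ll t\le N^c$. The proof reduces all errors by duality to one quadratic functional, whose remainder is estimated by iteration. Close encounters are controlled by a many-body Morawetz inequality.
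\end{abstract}

\tableofcontents

\section{Introduction}

We study $N\ge2$ identical charges in two dimensions under the mean-field scaling. Let $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ and $\D=\mathbb T^2\times\mathbb R^2$, and write $z=(x,v)$. Let $\Phi$ be the mean-zero solution of $-\Delta\Phi=2\pi(\delta_0-1)$. The force $K=-\nabla\Phi$ is odd, and near the origin it equals $x/|x|^2$ plus a smooth function. We set $K(0)=0$. The particles $Z_i=(X_i,V_i)$ solve
\begin{equation}\label{newton}
\dot X_i=V_i,\qquad \dot V_i=\frac1N\sum_{j\ne i}K(X_i-X_j).
\end{equation}
Conservation of energy prevents collisions. Hence \eqref{newton} defines a global, smooth, volume-preserving flow on configurations with distinct positions. The joint law $F_N$ solves the Liouville equation
\begin{equation}\label{liouville}
\partial_tF_N+\sum_{i}\Big(v_i\cdot\nabla_{x_i}+\frac1N\sum_{j\neq i}K(x_i-x_j)\cdot\nabla_{v_i}\Big)F_N=0,\qquad F_N|_{t=0}=f_0^{\otimes N}.
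\end{equation}
Its $m$-particle marginal $F_{N,m}$ should approach $f^{\otimes m}$, where $f$ solves the Vlasov--Poisson equation
\begin{equation}\label{vlasov}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*f,\qquad f|_{t=0}=f_0 .
\end{equation}
We use the norms $\|\phi\|_{n,q}=\max_{j\le n}\sup\la v\ra^{-q}|\nabla^j\phi|$ and $\|\phi\|_n=\|\phi\|_{n,0}$. We assume that $f_0$ is a positive probability density with
\begin{equation}\label{data}
f_0\le Ce^{-c|v|},\qquad \text{and for each $n$ there is $q$ with }\|\log f_0\|_{n,q}<\infty .
\end{equation}
Local Maxwellians with smooth positive density and temperature are examples. The solution of \eqref{vlasov} is global and keeps these properties; see Appendix~\ref{app}.

The correction to the mean-field limit is described by linear equations. The dual linearized Vlasov operator is
\[
\Ll_t\psi=v\cdot\nabla_x\psi+E\cdot\nabla_v\psi+\B_t\psi,\qquad \B_t\psi(z)=\int_\D K(x'-x)\cdot\nabla_v\psi(z')f_t(z')\,dz'.
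\]
We write $\psi_s=U_{s,t}\phi$ for the solution of $(\partial_s+\Ll_s)\psi=0$ with $\psi_t=\phi$. Set
\[
V_f(z,z')=\big(K(x-x')-E(x)\big)\cdot\nabla_v\log f(z),\qquad \Sigma=\big(V_f(z,z')+V_f(z',z)\big)f\otimes f.
\]
The limiting pair correlation $g$ and the Bogolyubov correction $f^{(1)}$ are defined by
\begin{align}
\la g_t,\Psi\ra&=-\int_0^t\big\la\Sigma_s,(U_{s,t}\otimes U_{s,t})\Psi\big\ra\,ds,\label{defg}\\
\la f^{(1)}_t,\phi\ra&=\int_0^t\!\!\iint K(x-x')\cdot\nabla_v(U_{s,t}\phi)(z)\,(g_s-f_s\otimes f_s)\,dz\,dz'\,ds.\label{deff1}
\end{align}
The last integral converges absolutely by Lemma~\ref{lem:g}. Our first result gives the optimal rate together with its coefficient.

\begin{theorem}\label{thm1}
Assume \eqref{data}, and let $T>0$ and $m\ge1$. There is a constant $C$ such that the following holds for all $N\ge \max(m,2)$ and $0\le t\le T$.
\begin{enumerate}
\item For test functions with $\|\phi_k\|_{15}\le1$,
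\[
\Big|\Big\la F_{N,m}(t)-f_t^{\otimes m}-\frac1NF^{(1)}_m(t),\ \phi_1\otimes\dots\otimes\phi_m\Big\ra\Big|\le CN^{-1-\frac1{300}},
\]
where
\[
F^{(1)}_m=\sum_kf^{(1)}(z_k)\prod_{j\ne k}f(z_j)+\sum_{k<l}g(z_k,z_l)\prod_{j\neq k,l}f(z_j).
\]
\item The relative entropy $H_N(t)=\int F_N\log(F_N/f^{\otimes N})$, not divided by $N$, satisfies
\[
\Big|H_N(t)+\int_0^t\!\!\iint K(x-x')\cdot\nabla_v\log f_s(z)\,g_s\,dz\,dz'\,ds\Big|\le CN^{-\frac1{300}}.
\]
In particular $H_N(t)\le C$, and $\|F_{N,n}(t)-f_t^{\otimes n}\|_{L^1}\le C\sqrt{n/N}$ for all $n\le N$.
\end{enumerate}
\end{theorem}

\begin{remark}
The rate $N^{-1}$ is attained for every admissible $f_0$. Indeed $g_t/t\to-\Sigma_0$ weakly as $t\to0$, and $\Sigma_0\neq0$ because it is unbounded near $x=x'$. Since $g_t$ has zero marginals, $F_2^{(1)}(t)\ne0$ for small $t>0$.
\end{remark}

The mean-field limit for Lipschitz forces goes back to \cite{BH,Dob}. The rate $N^{-1}$ and the Bogolyubov correction were obtained for smooth forces in \cite{Due}; see also \cite{PPS}. Khoury and Jabin \cite{KJ} reached the rate $N^{-1}$ for $K\in W^{1,\infty}\cap H^2$, on a short time interval and in total variation. The entropy bound $H_N\le C$ was proved for bounded forces by Jabin and Wang \cite{JW}.

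For unbounded forces the available results concern the limit itself. Forces of size $|x|^{-\alpha}$ with $\alpha<1$ are treated in \cite{HJ}, and the two-dimensional Coulomb force with an $N$-dependent cut-off in \cite{FP}. The duality method of Bresch, Duerinckx and Jabin \cite{BDJ} covers $K\in L^2_{\rm loc}$, which just excludes our case. Duerinckx and Jabin \cite{DJ} then derived \eqref{vlasov} from \eqref{newton}, for both signs of the force. They also identified the finite-dimensional distributions of the fluctuations. Nam and Nguyen \cite{NN} treat stronger singularities in the presence of a vanishing noise.

Neither \cite{DJ} nor \cite{NN} gives a rate for the marginals. The question is raised in \cite{NN}, and \cite{DJ} notes that a quantitative version of its method would give at best $N^{-\theta}$ for a small $\theta$. Tightness of the fluctuations in path space is also left open in \cite{DJ}. Our second result settles this for \eqref{newton}. Let $\mu_t=\frac1N\sum_i\delta_{Z_i(t)}$ and $\nu_t=\mu_t-f_t$.

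\begin{theorem}\label{thm2}
Assume \eqref{data}, and let $T,\eta>0$. There is $c>0$ such that for large $N$, with probability at least $1-e^{-N^c}$,
\[
\sup_{t\le T}\ \sup_{\|\phi\|_8\le1}\big|\la\nu_t,\phi\ra-\la\nu_0,U_{0,t}\phi\ra\big|\le N^{-1+\eta}.
\]
Consequently, for $s>10$, the process $\sqrt N\nu$ converges in law in $C([0,T];H^{-s}(\D))$ to the centered Gaussian process with covariance $\operatorname{Cov}_{f_0}(U_{0,t}\phi,U_{0,t'}\phi')$.
\end{theorem}

The correction of order $N^{-1}$ is the origin of collisional relaxation in a plasma. If $f_0=f_0(v)$, then $f=f_0$ is stationary. For $k\in2\pi\mathbb Z^2\setminus\{0\}$, let $\hat\Phi(k)=2\pi/|k|^2$ and
\[
\varepsilon(k,\omega)=1+2\pi\int_0^\infty te^{-i\omega t}\int_{\mathbb R^2}f(v)e^{itk\cdot v}\,dv\,dt .
\]
We call $f$ \emph{Penrose stable} if $\varepsilon(k,\omega)\neq0$ for all such $k$ and all $\operatorname{Im}\omega\le0$. The Lenard--Balescu operator is, in weak form,
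\[
\la\operatorname{LB}(f),\phi\ra=\pi\sum_{k}\hat\Phi(k)^2\iint\frac{\delta(k\cdot(v-v'))}{|\varepsilon(k,k\cdot v)|^2}\,k\cdot\big(\nabla\phi(v)-\nabla\phi(v')\big)\,f(v)\,k\cdot\nabla f(v')\,dv\,dv'.
\]

\begin{theorem}\label{thm3}
Let $f=f_0(v)$ satisfy \eqref{data} and be Penrose stable. There are $c,C>0$ such that, for all $N\ge2$, all $0\le t\le N^c$, and all $\phi=\phi(v)$ with $\|\phi\|_{15}\le1$,
\[
\Big|\Big\la F_{N,1}(t)-f-\frac tN\operatorname{LB}(f),\ \phi\Big\ra\Big|\le\frac CN .
\]
\end{theorem}

For smooth potentials, results of this type are due to Duerinckx and Saint-Raymond \cite{DS} and to Duerinckx \cite{Due}. To our knowledge, Theorem~\ref{thm3} is the first one for deterministic Coulomb particles.

Our method is closest to \cite{KJ}, which builds on \cite{BDJ}. In those works the error is the pairing of $V_f$ with the second dual cumulant of a bounded backward observable. The idea of \cite{KJ} is to insert an estimate already obtained into the remainder of the dual hierarchy, gaining $N^{-1/2}$ at the price of derivatives of $K$. We use this iteration along trajectories, and separately at each spatial scale.

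At distances larger than a small negative power of $N$, the loss of derivatives is affordable. At smaller distances we solve the dual equation only over a limited number of crossing times. The gain then comes from averaging along free motion, as in \cite{DJ}, and the device is a perturbed test function in the sense of \cite{PSV}. Distances below about $1/N$ are handled by a Morawetz inequality. Such multipliers come from \cite{LP}, were brought into the dual hierarchy in \cite{NN}, and are combined here with the convexity argument of \cite{CKSTT}. Our multiplier acts on the particles themselves and needs no noise. A stopping time for the density $F_N/f^{\otimes N}$ closes the estimates.

The results have limits. Repulsion is used in Lemma~\ref{lem:mor}, so the gravitational case is not covered. The rate $N^{-1}$ is proved against smooth test functions, and in total variation we obtain only $N^{-1/2}$. The exponent in Theorem~\ref{thm3} is small, far from the relaxation time $t\sim N$. The three-dimensional Coulomb problem remains open.

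\section{Duality and Quadratic Functionals}\label{sec2}

For a test function $\psi$ on $\D$ and a kernel $W$ on $\D^2$, define
\[
\Q_t[\psi]=N\iint K(x-x')\cdot\nabla_v\psi(z)\,\nu_t(dz)\nu_t(dz'),\qquad \Ss_t[W]=N\iint W\,\nu_t(dz)\nu_t(dz').
\]
We also view these as functions of $t$ and of a configuration $(z_1,\dots,z_N)$. Expanding $\mu\otimes\mu-f\otimes f$ in terms of $\nu$, equations \eqref{newton} and \eqref{vlasov} give
\begin{equation}\label{id1}
\frac d{dt}N\la\nu_t,\psi_t\ra=N\la\nu_t,(\partial_t+\Ll_t)\psi_t\ra+\Q_t[\psi_t].
\end{equation}
Thus, if $\psi$ solves the dual equation $(\partial_t+\Ll_t)\psi=0$, then
\begin{equation}\label{id2}
N\la\nu_t,\psi_t\ra-N\la\nu_0,\psi_0\ra=\I_t[\psi]:=\int_0^t\Q_s[\psi_s]\,ds.
\end{equation}
The function $\log f$ is one such solution, because it is transported and $\B_t\log f_t=0$. Both $F_N$ along trajectories and $\int f\log f$ are constant in time. Therefore, with $Z=(Z_1,\dots,Z_N)$,
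\begin{equation}\label{id3}
\log\frac{F_N}{f^{\otimes N}}(t,Z(t))=-\I_t[\log f].
\end{equation}
Here $\Q[\log f]=\frac1N\sum_{i,j}V_f(z_i,z_j)$. Integrating this sum against a backward observable and $f^{\otimes N}$ produces, apart from the diagonal, the pairing with the second dual cumulant used in \cite{BDJ,KJ}.

Applying \eqref{id1} in each variable of a symmetric $C^1$ kernel $\Psi$ gives the identity that we iterate:
\begin{equation}\label{id4}
\frac d{dt}\Ss_t[\Psi_t]=\Ss_t\big[(\partial_t+\Ll^{(1)}+\Ll^{(2)})\Psi_t\big]+2\Q_t[y_t],\qquad y_t(z)=\int\Psi_t(z,z')\,\nu_t(dz').
\end{equation}
The superscripts indicate the variable on which $\Ll_t$ acts. The remainder is again $\Q$, now evaluated at a test function of size about $N^{-1/2}$.

\subsection{The Limiting Correlation}

To treat fixed times and long times together, we assume from now on that on $[0,T]$
\begin{equation}\label{hyp}
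\begin{gathered}
f\le C_0e^{-c_0|v|},\qquad \|\log f\|_{15,q}+\|E\|_{15}\le C_0,\qquad 1+T\le\Lambda,\\
\|U_{s,t}\phi\|_n\le\Lambda\|\phi\|_n\quad(n\le15),\qquad \|U_{s,t}\phi\|_{L^2(f_s)}\le\Lambda\|\phi\|_{L^2(f_t)}.
\end{gathered}
\end{equation}
For fixed $T$ this holds with a constant $\Lambda$, by Appendix~\ref{app}. The constants below may depend on $c_0,C_0,q$, but not on $T$ or $\Lambda$.

Let $\la\Gamma^0_t,\Psi\ra=\int\Psi(z,z)f_t-\iint\Psi f_t\otimes f_t$. Then $\E\,\Ss_0[\Psi]=\la\Gamma_0^0,\Psi\ra$. For $\Psi_s=(U_{s,t}\otimes U_{s,t})\Psi$, the transport terms cancel in the derivative of $\la\Gamma_s^0,\Psi_s\ra$. An integration by parts in velocity gives
\[
\frac d{ds}\la\Gamma^0_s,\Psi_s\ra=-\la\Gamma^0_s,(\B^{(1)}+\B^{(2)})\Psi_s\ra=\la\Sigma_s,\Psi_s\ra .
\]
By \eqref{defg}, it follows that
\begin{equation}\label{cov}
\E\,\Ss_0\big[(U_{0,t}\otimes U_{0,t})\Psi\big]=\la\Gamma^0_t+g_t,\Psi\ra.
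\end{equation}
The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:g}
Under \eqref{hyp}, we have $\|g_t/(f_t\otimes f_t)\|_{L^2(f_t\otimes f_t)}\le C\Lambda^3$. Moreover, for every $n\ge0$ and $0<b\le1$,
\[
\int_0^T\!\!\iint_{|x-x'|\le b}\frac{\la v\ra^n\la v'\ra^n}{|x-x'|}\,\big(|g_t|+f_t\otimes f_t\big)\,dz\,dz'\,dt\le C_n\Lambda^4b^{1/2}.
\]
\end{lemma}

\subsection{Estimates under the Product Measure and Their Transfer}

Let $\PP_t^\circ$ denote the product measure $f_t^{\otimes N}$, and put $\|W\|_{\infty,2}=\sup_z\|W(z,\cdot)\|_{L^2(f_t)}$.

\begin{lemma}\label{lem:static}
Let $p\ge1$.
\begin{enumerate}
\item If $W$ is bounded and symmetric, then outside a set of $\PP^\circ_t$-probability $Ce^{-p}$,
\[
\Big|\Ss_t[W]-\frac1N\sum_iW(z_i,z_i)\Big|\le C\Big(p\|W\|_{L^2(f\otimes f)}+\frac{p^2}{\sqrt N}\|W\|_{\infty,2}+\frac{p^2}N\|W\|_\infty\Big).
\]
\item Let $\phi_y$ be bounded functions, indexed by $y\in\D$ with $|y|\le N$, and $N^{C}$-Lipschitz in $y$. Outside a set of $\PP^\circ_t$-probability $N^{C'}e^{-p}$,
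\[
\sup_y|\la\nu,\phi_y\ra|\le C\sup_y\Big(\sqrt{p/N}\,\|\phi_y\|_{L^2(f)}+\frac pN\|\phi_y\|_\infty\Big)+N^{-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde W$ be obtained by centering $W$ in each variable. Then $\Ss[W]=\frac1N\sum_{i,j}\tilde W(z_i,z_j)$. The inequality of Gin\'e, Lata\l a and Zinn \cite[Section~3]{GLZ} for bounded centered kernels states that, outside probability $Ce^{-p}$,
\[
\Big|\sum_{i\ne j}\tilde W(z_i,z_j)\Big|\le C\big(pN\|\tilde W\|_{L^2}+p^{3/2}N^{1/2}\|\tilde W\|_{\infty,2}+p^2\|\tilde W\|_\infty\big).
\]
Here we have bounded their operator norm by the Hilbert--Schmidt norm. The function $\tilde W(z,z)-W(z,z)$ has mean at most $\|W\|_{L^2}$ in absolute value and is bounded by $3\|W\|_{\infty,2}$. Hoeffding's inequality controls its empirical mean, which proves the first claim. The second is Bernstein's inequality on a net of polynomial cardinality.
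\end{proof}

For $L>0$, let $\sigma$ be the first time at which $|\I_t[\log f]|=L$, with $\sigma=T$ if there is no such time. By \eqref{id3}, every $h\ge0$ satisfies
\begin{equation}\label{dom}
\E\big[\mathbf 1_{t\le\sigma}\,h(Z(t))\big]\le e^L\int h\,f_t^{\otimes N}.
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $T\le N$. Suppose that $t\mapsto G(t,Z(t))$ is locally Lipschitz, with derivative bounded by
\[
\Upsilon=N^C\big(1+\max_i|V_i|\big)\sum_{i\ne j}|X_i-X_j|^{-1}.
\]
Then
\[
\PP\Big(\sup_{t\le\sigma}G(t,Z(t))>2\Big)\le N^{C'}e^L\sup_{t\le T}\PP^\circ_t\big(G(t,\cdot)>1\big)^{1/3}.
\]
\end{lemma}

\begin{proof}
On the event in question, either $G(0,Z(0))>1$ or $\int_0^\sigma\Upsilon\mathbf 1_{G>1}\,dt\ge1$. Apply Markov's inequality, then \eqref{dom}, then H\"older's inequality. The norm of $\Upsilon$ in $L^{3/2}(\PP_t^\circ)$ is bounded by a power of $N$.
\end{proof}

\section{Quantitative Estimates for the Quadratic Functional}\label{sec3}

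The three theorems rest on the following statement. For a solution $\psi$ of the dual equation, put
\[
\mathsf m_t[\psi]=\int_0^t\!\!\iint K(x-x')\cdot\nabla_v\psi_s(z)\,(g_s-f_s\otimes f_s)\,dz\,dz'\,ds.
\]

\begin{theorem}\label{thm4}
Let $0<\kappa\le1/125$. There are $\epsilon>0$ and $N_0$, depending only on $\kappa,c_0,C_0,q$, with the following property. Let $N\ge N_0$, $M=N^\kappa$ and $R=N^\epsilon$. Assume \eqref{hyp} with $\Lambda\le R^{1/100}$, and let $\psi$ solve the dual equation on $[0,T]$ with $\|\psi_t\|_{15,q}\le R$.

Then there is a deterministic kernel $\Theta$ with $\|\Theta\|_\infty\le N$ and
\begin{equation}\label{main0}
\big|\E\,\Ss_0[\Theta]-\mathsf m_T[\psi]\big|\le M^{-1},
\end{equation}
and an event of probability at least $1-\exp(-R^{1/11})$ on which
\begin{equation}\label{main1}
\big|\I_T[\psi]-\Ss_0[\Theta]\big|\le M^{-9/20}.
\end{equation}
On the same event, every measurable family $(\varphi_s)$ of test functions satisfies
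\begin{equation}\label{main2}
\int_0^T|\Q_s[\varphi_s]|\,ds\le M\sup_s\|\varphi_s\|_8 .
\end{equation}
\end{theorem}

Throughout this section $N$ is large. The exponents $C$ in $R^C$ depend only on $q$, and finitely many of them occur. We fix $\epsilon$ so small that $R^C\le M^{1/100}$ for all of these. Constants, powers of $\log N$, and factors $T$ or $\Lambda$ are absorbed into $R^C$.

\subsection{Decomposing the Force}

Let $\zeta$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set
\[
K_{<b}=\zeta(|x|/b)K,\qquad K_{>b}=K-K_{<b},\qquad \chi(v)=\zeta(|v|/2R).
\]
Let $\ell$ be the largest power of $2$ not exceeding $N^{-1}M^{-1/2}$, and let $b_*$ be the largest one not exceeding $M^{-4}$. Put $r=N^{-1/2}$. For $\varphi\in\{\psi,\log f\}$, define
\[
W^b_\varphi=\tfrac12K_{>b}(x-x')\cdot\big(\nabla_v\varphi(z)-\nabla_v\varphi(z')\big)\chi(v)\chi(v').
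\]
Let $\mathcal V$ be the list of the following $\mathcal O(\log N)$ symmetric kernels, each attached to a scale $b$:
\begin{itemize}
\item the kernels $W^b_\varphi-W_\varphi^{2b}$, for $\varphi\in\{\psi,\log f\}$ and $b=\ell,2\ell,\dots,b_*/2$;
\item at scale $b=\ell$, the nonnegative shell kernel
\[
V_{\rm sh}=\ell^{-1}\big(\zeta(|x-x'|/4\ell)-\zeta(|x-x'|/\ell)\big)\big(|v-v'|^2+\ell^2\big)^{1/2}\chi(v)\chi(v').
\]
\end{itemize}
A kernel $V\in\mathcal V$ at scale $b$ is supported in $\{b/2\le|x-x'|\le4b,\ |v|,|v'|\le2R\}$, and
\begin{equation}\label{adm}
|V|\le R^C\,\frac{|v-v'|+b}{b},\qquad b|\nabla_{x,x'}V|+|\nabla_{v,v'}V|+|\partial_tV|\le\frac{R^C}b.
\end{equation}
Its second derivatives are bounded by a power of $N$. With $\tau=Mb$, we associate to $V$ the kernels
\[
\Psi_V=-\int_0^\tau\Big(1-\frac s\tau\Big)V(t,x+sv,v,x'+sv',v')\,ds,\qquad \mathcal R_V=V-(\partial_t+\Ll^{(1)}+\Ll^{(2)})\Psi_V,
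\]
and the function $y_V=\int\Psi_V(\cdot,z')\,\nu(dz')$.

\begin{lemma}\label{lem:corr}
Let $W$ be $\Psi_V$ or $\mathcal R_V$. Then
\[
\|W\|_{\infty,2}+N^{-1}\|W\|_\infty+\sup_z|W(z,z)|\le R^CM^{-1/2}.
\]
Moreover $\|\nabla_v\Psi_V\|_\infty\le R^CM^2$ and $\|\nabla_v\Psi_V\|_{\infty,2}\le R^CM^{-1}$.
\end{lemma}

\begin{proof}
The kernel $\Psi_V$ vanishes near the diagonal $z=z'$. It is supported in $|x-x'|\le8RMb\le8RM^{-3}$. By \eqref{adm}, it is bounded by $R^CM^2$, and so are $\partial_t\Psi_V$ and $\nabla_{v,v'}\Psi_V$. These kernels therefore have $\|\cdot\|_{\infty,2}$ norm at most $R^CM^{-1}$. The integral of $|K|$ over any disc of radius $a$ is at most $Ca$, so also $|\B^{(i)}\Psi_V|\le R^CM^{-1}$.

An integration by parts in $s$ gives
\[
V-(v\cdot\nabla_x+v'\cdot\nabla_{x'})\Psi_V=\bar V:=\frac1\tau\int_0^\tau V(t,x+sv,v,x'+sv',v')\,ds.
\]
Every other term of $\mathcal R_V$ has just been estimated. The segment $x-x'+s(v-v')$, $s\le\tau$, has length at most $4RM^{-3}$. It spends time at most $8b/|v-v'|$ in the disc of radius $4b$. The first bound in \eqref{adm} thus gives $|\bar V|\le R^C/(Mb)$, and hence
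\[
N^{-1}\|\bar V\|_\infty\le R^C/(NM\ell)\le R^CM^{-1/2}.
\]
Integrating first in $x'$, we find $\int|\bar V(z,z')|f(z')\,dz'\le R^Cb$. The product of the two bounds gives $\|\bar V\|_{\infty,2}^2\le R^C/M$. Finally $\bar V(z,z)=0$.
\end{proof}

\subsection{Good Configurations}

Write $x_{ij}=x_i-x_j$ and $v_{ij}=v_i-v_j$. For $\mathbf k=(k,k')\in\mathbb Z^4$, let
\[
e_{\mathbf k}(z)=\chi(v)\exp\big(2\pi ik\cdot x+i\pi k'\cdot v/4R\big).
\]
We call a configuration \emph{good at time $t$} if the following bounds hold, for all $\mathbf k\in\mathbb Z^4$ and $V\in\mathcal V$:
\begin{align}
&\max_i|v_i|\le R, &&\min_{i\neq j}|x_{ij}|\ge e^{-R},\tag{G1}\\
&\sum_{i\ne j}\zeta(|x_{ij}|/4\ell)\le R, &&\frac1N\sum_{i\ne j}\frac{\zeta(|x_{ij}|/2r)}{|x_{ij}|\vee\ell}\le RN^{1/2},\tag{G2}\\
&\sup_x\frac1N\sum_j\frac1{|x-x_j|\vee\ell}\le RM^{1/2}, &&\|K_{>r}*\nu\|_\infty\le RN^{-1/2},\tag{G3}\\
&|\la\nu,e_{\mathbf k}\ra|\le RN^{-1/2}\la\mathbf k\ra, &&\big|\Ss[K_{>\ell}(x-x')e_{\mathbf k}(z)]\big|\le RM^{1/2}\la\mathbf k\ra^2,\tag{G4}\\
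&|\Ss[\Psi_V]|+|\Ss[\mathcal R_V]|\le R^CM^{-1/2}, &&\|\nabla_vy_V\|_\infty\le R^CN^{-1/2}M^{-1}.\tag{G5}
\end{align}
From now on we take $L=R^{1/4}$ in the definition of $\sigma$.

\begin{lemma}\label{lem:good}
With probability at least $1-e^{-L}$, the configuration $Z(t)$ is good for all $t\le\sigma$.
\end{lemma}

\begin{proof}
Put $p=R^{1/3}$. We first check that under $\PP^\circ_t$, outside probability $e^{-p/2}$, each bound holds with a factor $2$ to spare. The second bound in (G1) is read here as $\max\log(1/|x_{ij}|)\le R$.

For (G1), the failure probabilities are at most $CNe^{-c_0R/4}$ and $CN^2e^{-R}$. For (G2), note that for $W\ge0$
\[
\frac1N\sum_{i\ne j}W(z_i,z_j)\le\Ss[W]-\frac1N\sum_iW(z_i,z_i)+2N\sup_z\int W(z,z')f(z')\,dz'.
\]
Lemma~\ref{lem:static}(1) then bounds the two sums by $Cp^2$ and by $C(p\sqrt{\log N}+p^2M^{1/2}+Nr)$.

Lemma~\ref{lem:static}(2) bounds the two quantities in (G3) by $CpM^{1/2}$ and by $Cp\sqrt{\log N/N}$. For (G4) with $|\mathbf k|\le N^2$, use Lemma~\ref{lem:static} and a union bound. The symmetrized kernel vanishes on the diagonal, is bounded by $C/\ell$, and has $\|\cdot\|_{\infty,2}$ norm at most $C\sqrt{\log N}$. For $|\mathbf k|>N^2$ the bounds are trivial. Finally, (G5) follows from Lemmas~\ref{lem:static} and~\ref{lem:corr}.

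For each condition, let $G$ be twice the ratio of its left side to its right side, with the supremum over $\mathbf k$ in (G4). Each $G$ is $N^C$-Lipschitz in time and in the configuration, except for the logarithm of the minimal distance. In all cases the hypothesis of Lemma~\ref{lem:transfer} holds. The total failure probability is at most $N^Ce^{L-p/6}\le e^{-L}$.
\end{proof}

Pairs at distance at most $\ell$ form the \emph{core}. To measure their contribution, set $w_0=R^4N^{-1/2}$ and
\[
d(w)=\frac1R\min\Big(\frac{|w|^2}{w_0},|w|\Big)+\frac1{Nw_0},\qquad \J=\frac1N\sum_{i\ne j,\ |x_{ij}|\le\ell}\frac{d(v_{ij})}{|x_{ij}|}.
\]
The arithmetic--geometric mean inequality gives
\begin{equation}\label{dlow}
|w|+N^{-1/2}\le2R^5d(w).
\end{equation}

\begin{lemma}\label{lem:crude}
At a good configuration, every test function $\varphi$ satisfies
\begin{align}
|\Q[\varphi]|&\le R^CN^{1/2}(1+\J)\,\|\nabla_v\varphi\|_\infty,\label{c1}\\
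|\Q[\varphi]|&\le R^C(M^{1/2}+\J)\,\|\varphi\|_8,\label{c2}\\
|\la\nu,\varphi\ra|&\le R^CN^{-1/2}\|\varphi\|_6.\label{c3}
\end{align}
For $\varphi\in\{\psi,\log f\}$ we also have
\begin{equation}\label{c4}
\big|\Q[\varphi]-\Ss[W^\ell_\varphi]\big|\le R^C(\J+M^{-1/2}).
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{c1}, split $K=K_{>r}+K_{<r}$. The first part is controlled by (G3). In the second part, the terms containing $f$ are at most $CNr\|\nabla_v\varphi\|_\infty$. In the $\mu\otimes\mu$ term, use (G2) for pairs outside the core and \eqref{dlow} for pairs in the core.

Next consider the contribution of $K_{<\ell}$ to $\Q[\varphi]$. As $K_{<\ell}$ is odd, its $\mu\otimes\mu$ term equals
\[
\frac1{2N}\sum_{i\neq j}K_{<\ell}(x_{ij})\cdot\big(\nabla_v\varphi(z_i)-\nabla_v\varphi(z_j)\big).
\]
By (G1), $\ell\le N^{-1/2}$ and \eqref{dlow}, this is at most $R^C\J\|\varphi\|_{2,q}$. The terms containing $f$ are at most $R^CN\ell\|\varphi\|_{2,q}$. In the contribution of $K_{>\ell}$ we may insert the cut-offs $\chi$ at a cost $e^{-c_0R/2}\|\varphi\|_{2,q}$, since no particle lies in $|v|>R$. This proves \eqref{c4}.

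Finally, expand $\zeta(|v|/4R)\varphi$ in Fourier series on $\mathbb T^2\times[-4R,4R]^2$. This gives $\chi\varphi=\sum a_{\mathbf k}e_{\mathbf k}$ with $|a_{\mathbf k}|\le R^C\la\mathbf k\ra^{-n}\|\varphi\|_n$. With $n=6$ and (G4) we obtain \eqref{c3}. The same expansion of $\nabla_v\varphi$, with $n=7$, bounds the contribution of $K_{>\ell}$ and proves \eqref{c2}.
\end{proof}

\subsection{First Iteration and the Core Estimate}

In this subsection and the next, $t\le T$ is a time such that $Z(s)$ is good for all $s\le t$. For $V\in\mathcal V$, identity \eqref{id4} reads
\[
\Ss_s[V]=\frac d{ds}\Ss_s[\Psi_V]+\Ss_s[\mathcal R_V]-2\Q_s[y_V].
\]
We insert the crude estimate \eqref{c1} into the last term and use (G5). This gives
\begin{equation}\label{avg}
\Big|\int_0^t\Ss_s[V]\,ds\Big|\le R^CM^{-1/2}\Big(1+\int_0^t\J\,ds\Big),\qquad V\in\mathcal V.
\end{equation}
The integral of $\J$ is finite because there are no collisions. The next lemma shows that it is small.

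\begin{lemma}\label{lem:mor}
We have $\int_0^t\J\,ds\le R^CM^{-1/2}$.
\end{lemma}

\begin{proof}
\textbf{Step 1: The multiplier.} Let $\vartheta$ be smooth and nondecreasing, with $\vartheta(a)=a$ for $a\le1$ and $\vartheta(a)=2$ for $a\ge3$. Define
\[
\xi(x)=\zeta(|x|/2\ell)\Big(\frac{|x|}\ell\Big)^{1/R}\frac x{|x|},\qquad \eta(w)=\vartheta\Big(\frac{|w|}{w_0}\Big)\frac w{|w|},\qquad \mathcal A=\frac1N\sum_{i\ne j}\xi(x_{ij})\cdot\eta(v_{ij}).
\]
By (G2), at most $R$ ordered pairs are within distance $2\ell$. In particular $|\mathcal A|\le4R/N$.

On the disc $|x|\le\ell$, the field $\xi$ is the gradient of a convex function. If moreover $|x|\ge e^{-R}$, then
\begin{equation}\label{xi1}
\nabla\xi(x)\ge\frac{\operatorname{Id}}{eR|x|},\qquad \frac x{|x|}\cdot\xi(x)\ge\frac1e.
\end{equation}
Since $|\xi|\le2$ and $|\nabla\xi|\le C/|x|$, we have everywhere
\begin{equation}\label{xi2}
|\xi(x)-\xi(x')|\le\frac{C|x-x'|}{\max(|x|,|x'|)}.
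\end{equation}
The matrix $\nabla\eta$ is symmetric and even in $w$, and it equals $\operatorname{Id}/w_0$ for $|w|\le w_0$. Also $|\nabla\eta|\le C/w_0$ and $|\nabla^2\eta|\le C/w_0^2$.

Put $n_{ij}=\nabla\eta(v_{ij})\xi(x_{ij})=-n_{ji}$ and $n_{ii}=0$. Then
\begin{equation}\label{dA}
\dot{\mathcal A}=\frac1N\sum_{i\ne j}\eta(v_{ij})\cdot\nabla\xi(x_{ij})v_{ij}+\frac2N\sum_{i,j}\dot V_i\cdot n_{ij}.
\end{equation}

\textbf{Step 2: Terms outside the core.} In the first sum, the pairs with $\ell<|x_{ij}|\le2\ell$ contribute at least $-\frac CN\sum_{i\ne j}V_{\rm sh}(z_i,z_j)$.

In the second sum, write $K=K^c+K^o$ with $K^c(x)=x|x|^{-2}\mathbf 1_{|x|\le\ell}$. Then $|K^o|\le C/(|x|\vee\ell)$. By (G3), the contribution of $K^o$ is at most
\[
\frac{CR}{Nw_0}\,RM^{1/2}\le CM^{1/2}N^{-1/2}.
\]
Since $K^c$ is odd, its contribution equals
\begin{equation}\label{triple}
\frac1{N^2}\sum_{i\ne k}\sum_jK^c(x_{ik})\cdot(n_{ij}-n_{kj}).
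\end{equation}
For each pair $(i,k)$, at most $R$ indices $j$ give a nonzero term.

\textbf{Step 3: Fast pairs.} For a core pair let $\J_{ik}=d(v_{ik})/(N|x_{ik}|)$. Call the pair \emph{fast} if $|v_{ik}|>w_0/R^2$, and \emph{slow} otherwise. The vector $\eta(w)$ is a nonnegative multiple of $w$, and $\eta(w)\cdot w\ge\min(|w|^2/w_0,|w|)$. So by \eqref{xi1}, a core pair contributes at least
\begin{equation}\label{kin}
\frac1{eN|x_{ik}|}\cdot\frac1R\min\Big(\frac{|v_{ik}|^2}{w_0},|v_{ik}|\Big)
\end{equation}
to the first sum in \eqref{dA}. For a fast pair, the choice of $w_0$ gives
\begin{equation}\label{fast}
\frac1R\min\Big(\frac{|v_{ik}|^2}{w_0},|v_{ik}|\Big)\ge\frac{w_0}{R^5}=\frac{R^3}{Nw_0}.
\end{equation}
Hence \eqref{kin} is at least $\J_{ik}/(2e)$. The terms of this pair in \eqref{triple} have total size at most $CR/(N^2w_0|x_{ik}|)\le CR^{-2}\J_{ik}$.

\textbf{Step 4: Slow pairs.} Let $(i,k)$ be slow. The two terms $j\in\{i,k\}$ in \eqref{triple} add up to
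\[
\frac{2K^c(x_{ik})\cdot\xi(x_{ik})}{N^2w_0}\ge\frac2{eN^2w_0|x_{ik}|}.
\]
Together with \eqref{kin}, they give at least $\J_{ik}/e$. For $j\notin\{i,k\}$, write
\[
n_{ij}-n_{kj}=\big(\nabla\eta(v_{ij})-\nabla\eta(v_{kj})\big)\xi(x_{kj})+\nabla\eta(v_{ij})\big(\xi(x_{ij})-\xi(x_{kj})\big).
\]
The first part is at most $C/(R^2w_0)$. After summation over $j$ it contributes at most $CR^{-1}\J_{ik}$. For the second part there are three cases.
\begin{itemize}
\item Suppose $\max(|x_{ij}|,|x_{kj}|)>\ell$. By \eqref{xi2}, the term in \eqref{triple} is at most $C/(N^2w_0\ell)$ in size. At most $R^2$ triples contribute, for a total of at most $CM^{1/2}N^{-1/2}$.
\item Suppose both distances are at most $\ell$ and $|v_{ij}|\le w_0$. Then $\nabla\eta(v_{ij})=\operatorname{Id}/w_0$. Since $x_{ik}=x_{ij}-x_{kj}$, the term is nonnegative by convexity.
\item Suppose both distances are at most $\ell$ and $|v_{ij}|>w_0$. Then $(i,j)$ is a fast core pair. By \eqref{xi2}, the term is at most $C/(N^2w_0|x_{ij}|)$ in size. Summing over at most $R$ indices $k$ and using \eqref{fast}, we get at most $CR^{-2}\J_{ij}$.
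\end{itemize}

\textbf{Step 5: Conclusion.} Since $1/(2e)>1/6$, for large $N$ these estimates give
\[
\dot{\mathcal A}\ge\frac16\J-\frac CN\sum_{i\ne j}V_{\rm sh}(z_i,z_j)-CM^{1/2}N^{-1/2}.
\]
Moreover $\frac1N\sum_{i\neq j}V_{\rm sh}(z_i,z_j)\le\Ss[V_{\rm sh}]+CRN\ell$. We integrate in time and apply \eqref{avg} to $V_{\rm sh}$. The result is
\[
\int_0^t\J\,ds\le R^CM^{-1/2}\Big(1+\int_0^t\J\,ds\Big).
\]
As $R^CM^{-1/2}\le\frac12$, the lemma follows.
\end{proof}

We now sum \eqref{avg} over the dyadic scales and use \eqref{c4} and Lemma~\ref{lem:mor}. For $\varphi\in\{\psi,\log f\}$ we obtain
\begin{equation}\label{soft}
\Big|\I_t[\varphi]-\int_0^t\Ss_s[W_\varphi^{b_*}]\,ds\Big|\le R^CM^{-1/2}.
\end{equation}

\subsection{Second Iteration}

The kernel $W^{b_*}_\varphi$ is smooth, so we can solve the dual equation for it on the whole time interval. Define
\[
\Theta^\varphi_{s,t}=\int_s^t(U_{s,u}\otimes U_{s,u})W_\varphi^{b_*}(u)\,du.
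\]
Then $(\partial_s+\Ll^{(1)}+\Ll^{(2)})\Theta^\varphi_{s,t}=-W_\varphi^{b_*}(s)$ and $\Theta^\varphi_{t,t}=0$. By \eqref{hyp},
\[
\|\Theta^\varphi_{s,t}\|_\infty\le R^CM^4,\qquad \|\Theta^\varphi_{s,t}\|_{C^{14}(\D^2)}\le R^Cb_*^{-15}\le R^CM^{60}.
\]
Let $y_s=\int\Theta^\varphi_{s,t}(\cdot,z')\,\nu_s(dz')$. Identity \eqref{id4} gives
\[
\int_0^t\Ss_s[W_\varphi^{b_*}]\,ds=\Ss_0[\Theta^\varphi_{0,t}]+2\int_0^t\Q_s[y_s]\,ds.
\]
By \eqref{c3}, $\|y_s\|_8\le R^CN^{-1/2}M^{60}$. By \eqref{c2} and Lemma~\ref{lem:mor}, the last integral is therefore at most $R^CN^{-1/2}M^{61}$. This is at most $R^CM^{-1/2}$, because $\kappa\le1/125$. Combining with \eqref{soft},
\begin{equation}\label{expansion}
\big|\I_t[\varphi]-\Ss_0[\Theta^\varphi_{0,t}]\big|\le R^CM^{-1/2},\qquad\varphi\in\{\psi,\log f\}.
\end{equation}
The quantity $\Ss_0[\Theta^\varphi_{0,t}]$ depends only on the independent initial data. Since $W_\varphi^{b_*}$ vanishes on the diagonal, \eqref{cov} gives
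\begin{equation}\label{mean}
\E\,\Ss_0[\Theta^\varphi_{0,t}]=\int_0^t\big\la g_s-f_s\otimes f_s,W_\varphi^{b_*}(s)\big\ra\,ds.
\end{equation}

\subsection{Proof of Theorem~\ref{thm4}}

\begin{proof}
We first show that $\sigma=T$ with high probability. Take $\varphi=\log f$ and write $\Theta_t=\Theta^{\log f}_{0,t}$. By \eqref{hyp},
\[
\|W^{b_*}_{\log f}\|_{L^2(f\otimes f)}\le C\sqrt{\log N},\qquad \|\Theta_t\|_{L^2(f_0\otimes f_0)}\le C\Lambda^3\sqrt{\log N}.
\]
Lemma~\ref{lem:g} bounds \eqref{mean} by $C\Lambda^4\sqrt{\log N}$. The same bound therefore holds for
\[
\int\Theta_t(z,z)f_0=\E\,\Ss_0[\Theta_t]+\iint\Theta_t\,f_0\otimes f_0.
\]
Apply Lemma~\ref{lem:static}(1) with $p=R^{1/10}$, and apply Hoeffding's inequality to the diagonal sum. The map $t\mapsto\Ss_0[\Theta_t]$ is $N^2$-Lipschitz, so a union bound over a polynomial grid of times suffices. Outside probability $N^Ce^{-R^{1/10}}$ we obtain
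\[
\sup_{t\le T}|\Ss_0[\Theta_t]|\le CR^{1/10}\Lambda^4\sqrt{\log N}\le L/2.
\]
Intersect this event with that of Lemma~\ref{lem:good}. The intersection has probability at least $1-\exp(-R^{1/11})$. On it, \eqref{expansion} holds at $t=\sigma$ and gives $|\I_\sigma[\log f]|\le L/2+1<L$. Hence $\sigma=T$, and the configuration is good throughout $[0,T]$.

Now \eqref{main2} follows from \eqref{c2} and Lemma~\ref{lem:mor}. With $\Theta=\Theta^\psi_{0,T}$, estimate \eqref{main1} follows from \eqref{expansion}.

It remains to prove \eqref{main0}. For any $n$, the kernel $W_\psi^{b_*}$ differs from the symmetrization of $K(x-x')\cdot\nabla_v\psi(z)$ by at most
\[
CR\,\frac{\la v\ra^q\la v'\ra^q}{|x-x'|}\Big(\mathbf 1_{|x-x'|\le b_*}+R^{-n}\la v\ra^n\la v'\ra^n\Big).
\]
By \eqref{mean} and Lemma~\ref{lem:g}, the left side of \eqref{main0} is at most $C_nR\Lambda^4(b_*^{1/2}+R^{-n})$. Choose $n\ge2\kappa/\epsilon$. Then this is at most $M^{-1}$.
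\end{proof}

\section{Proofs of Theorems~\ref{thm1} and~\ref{thm2}}\label{sec4}

Here $T$ is fixed, so $\Lambda$ is a constant and Theorem~\ref{thm4} applies for large $N$. It applies equally on any shorter interval $[0,t]$. Bounded values of $N$ are absorbed into the constants.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Choose $\kappa<\min(\eta,1/125)$. By \eqref{id2} and \eqref{main2}, on a single event and for all $t$ and $\phi$,
\[
N\big|\la\nu_t,\phi\ra-\la\nu_0,U_{0,t}\phi\ra\big|\le\int_0^t|\Q_s[U_{s,t}\phi]|\,ds\le M\Lambda\|\phi\|_8 .
\]
This is the first claim.

For $s>10$ we have $\|\phi\|_8\le C\|\phi\|_{H^s}$. It is therefore enough to prove the central limit theorem for $\phi\mapsto\sqrt N\la\nu_0,U_{0,t}\phi\ra$. Since $\partial_tU_{0,t}\phi=U_{0,t}\Ll_t\phi$, Appendix~\ref{app} gives
\[
|U_{0,t}\phi(z)|+|\partial_tU_{0,t}\phi(z)|\le C\la v\ra\|\phi\|_1 .
\]
So this process is a normalized sum of independent, identically distributed, centered and square-integrable elements of the Hilbert space $H^1(0,T;H^{-s})$. The central limit theorem holds in that space, which embeds continuously in $C([0,T];H^{-s})$.
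\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take $\kappa=1/125$ and $\delta=1/300$, so that $M^{-9/20}\le N^{-\delta}$. Let $\|\phi\|_{15}\le1$ and $\psi_s=U_{s,t}\phi$. By \eqref{id2}, $|\I_t[\psi]|\le CN\Lambda$. Also $|\Ss_0[\Theta]|\le4N^2$. The exceptional event in Theorem~\ref{thm4} is therefore negligible in expectation. Taking expectations in \eqref{id2}, we get from \eqref{main0} and \eqref{main1}
\begin{equation}\label{first}
N\,\E\la\nu_t,\phi\ra=\mathsf m_t[\psi]+\mathcal O(N^{-\delta})=\la f^{(1)}_t,\phi\ra+\mathcal O(N^{-\delta}).
\end{equation}
By Theorem~\ref{thm2}, $\la\nu_t,\phi\ra-\la\nu_0,U_{0,t}\phi\ra=\mathcal O(N^{-3/4})$ in every $L^p(\PP)$ with $p<\infty$. Hence products of three or more factors $\la\nu_t,\phi_k\ra$ have expectation $\mathcal O(N^{-3/2})$. By \eqref{cov},
\[
\E\big[\la\nu_t,\phi_k\ra\la\nu_t,\phi_l\ra\big]=N^{-1}\la\Gamma^0_t+g_t,\phi_k\otimes\phi_l\ra+\mathcal O(N^{-5/4}).
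\]
By exchangeability and removal of the coinciding indices, $\la F_{N,m}(t),\phi_1\otimes\dots\otimes\phi_m\ra$ equals, up to $\mathcal O(N^{-2})$, the expectation of
\[
\prod_k\la\mu_t,\phi_k\ra-\frac1N\sum_{k<l}\big(\la\mu_t,\phi_k\phi_l\ra-\la\mu_t,\phi_k\ra\la\mu_t,\phi_l\ra\big)\prod_{j\ne k,l}\la\mu_t,\phi_j\ra .
\]
Substitute $\mu_t=f_t+\nu_t$ and use the preceding estimates. The terms containing $\Gamma_t^0$ cancel, and the first assertion follows.

For the second assertion, \eqref{id3} gives $H_N(t)=-\E\,\I_t[\log f]$. We have $|\log f|\le C\la v\ra^q$, and $\Phi$ is bounded below. Conservation of energy thus bounds $\E|\I_t[\log f]|^2$ by a power of $N$. The exceptional event is again negligible, and Theorem~\ref{thm4} with $\psi=\log f$ gives
\[
H_N(t)=-\mathsf m_t[\log f]+\mathcal O(N^{-\delta}).
\]
The $f\otimes f$ term in $\mathsf m_t[\log f]$ vanishes, since $\int\nabla_vf\,dv=0$. Finally, by superadditivity, the entropy of $F_{N,n}$ relative to $f^{\otimes n}$ is at most $H_N/\lfloor N/n\rfloor$. Pinsker's inequality concludes the proof.
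\end{proof}

\section{Proof of Theorem~\ref{thm3}}\label{sec5}

\begin{proof}
Here $E=0$, and $U_{s,t}=U_{t-s}$ depends only on $t-s$. The first two steps are the classical linear analysis, compare \cite{DS}. We include them because the sum over $k$ has to be controlled.

\textbf{Step 1: The linearized flow.} For $k\neq0$ we have $U_t[e^{ik\cdot x}A(v)]=e^{ik\cdot x}A_t(v)$, where
\begin{equation}\label{At}
A_t(v)=e^{itk\cdot v}\Big(A(v)+\int_0^te^{-isk\cdot v}\beta(s)\,ds\Big),\qquad \beta(t)=-\hat\Phi(k)\int ik\cdot\nabla f\,A_t\,dv.
\end{equation}
Define
\[
\beta^0_A(t)=-\hat\Phi(k)\int ik\cdot\nabla f\,A\,e^{itk\cdot v}\,dv .
\]
Then $\beta$ solves the Volterra equation $\beta=\beta^0_A+\beta^0_1*\beta$. With the notation $\tilde\beta(\omega)=\int_0^\infty e^{-i\omega t}\beta(t)\,dt$, we have $\varepsilon=1-\tilde\beta_1^0$.

Let $\|\beta\|_*=\int_0^\infty(1+t)^2|\beta|\,dt$. Four integrations by parts in $v$ give $\|\beta_A^0\|_*\le C|k|^{-2}\|A\|_4$. It follows that
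\[
\beta=\beta^0_A+\mathcal G_k*\beta_A^0,\qquad \|\mathcal G_k\|_*\le C|k|^{-2}.
\]
For large $k$ this is a Neumann series. For the finitely many other $k$ it is the weighted Paley--Wiener theorem \cite[Chapter~4]{GLS}. That theorem states that a kernel with finite $\|\cdot\|_*$ has a resolvent with finite $\|\cdot\|_*$ when one minus its transform has no zero in the closed half-plane.

We also have $|\beta^0_A(t)|\le C|k|^{-1}\|A\|_{L^2(f)}$. Hence \eqref{At} shows that $U_t$ has norm at most $C(1+t)$ on $L^2(f)$.

For the norms $\|\cdot\|_n$, let $T_t$ denote free transport and write
\[
U_t\phi=T_t\phi+\int_0^tT_{t-s}\B U_s\phi\,ds .
\]
The function $\B U_s\phi-\B T_s\phi$ depends only on $x$. Its Fourier coefficients are of the form $\mathcal G_k*\beta^0_A$, and they are at most $C|k|^{-n-3}\|\phi\|_n$. Its norm $\|\cdot\|_n$ is therefore at most $C\|\phi\|_n$. The operator $\B$ is bounded in these norms, and $T_t$ grows like $(1+t)^n$. So \eqref{hyp} holds with $\Lambda=C(1+T)^{C}$.

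\textbf{Step 2: The long-time limit of the correction.} Let $A=\nabla\phi$. Let $1_t$ denote the amplitude \eqref{At} for the datum $1$. By \eqref{cov},
\[
c_k(t):=\big\la g_t,e^{ik\cdot(x-x')}A(v)\big\ra=\int\big(A_t\overline{1_t}-A\big)f\,dv.
\]
By Step 1, $|c_k(t)|\le C|k|^{-2}$ and $|c_k(t)-c_k(\infty)|\le C|k|^{-2}(1+t)^{-2}$, where
\[
c_k(\infty)=\int\Big[\Big(A+\frac{\tilde\beta^0_A}\varepsilon\Big)\frac1{\bar\varepsilon}-A\Big]f\,dv
\]
and the transforms are evaluated at $\omega=k\cdot v$.

By translation invariance, $\iint g_tA(v)\,dv\,dv'$ is a function of $x-x'$. The bound on $c_k$ shows that it belongs to $L^3(\mathbb T^2)$. As $K\in L^{3/2}$, we may pair it with $K=-\sum_kik\hat\Phi(k)e^{ik\cdot x}$ term by term. The pairing is real, so
\[
\la g_t,K(x-x')\cdot\nabla\phi(v)\ra=\sum_k\hat\Phi(k)\,k\cdot\operatorname{Im}c_k(t),
\]
and the terms of this series are $\mathcal O(|k|^{-3})$. The Plemelj formula gives
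\[
\operatorname{Im}\tilde\beta^0_A(\omega)=-\pi\hat\Phi(k)\int k\cdot\nabla f(v')\,A(v')\,\delta(k\cdot v'-\omega)\,dv',
\]
and $\operatorname{Im}\varepsilon=-\operatorname{Im}\tilde\beta_1^0$. Moreover
\[
\operatorname{Im}c_k(\infty)=\int\frac{A\operatorname{Im}\varepsilon+\operatorname{Im}\tilde\beta_A^0}{|\varepsilon|^2}\,f\,dv .
\]
Substituting, we find $\sum_k\hat\Phi(k)\,k\cdot\operatorname{Im}c_k(\infty)=\la\operatorname{LB}(f),\phi\ra$. The $f\otimes f$ term in $\mathsf m_t[\phi]$ vanishes because $\int K=0$. Since $(1+t)^{-2}$ is integrable,
\begin{equation}\label{lb}
\big|\mathsf m_t[\phi]-t\la\operatorname{LB}(f),\phi\ra\big|\le C\qquad\text{for all }t\ge0.
\end{equation}

\textbf{Step 3: Conclusion.} Take $\kappa=1/125$. Choose $c>0$ so small that $C(1+N^c)^C\le R^{1/100}$ for large $N$. A function $\phi(v)$ satisfies $\Ll\phi=0$. Theorem~\ref{thm4} therefore applies with $\psi=\phi$ on $[0,t]$, for every $t\le N^c$. As in \eqref{first},
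\[
N\la F_{N,1}(t)-f,\phi\ra=\mathsf m_t[\phi]+\mathcal O(N^{-1/300}).
\]
Together with \eqref{lb}, this proves the theorem.
\end{proof}

\appendix
\section{Linear Estimates}\label{app}

\subsection*{The Vlasov solution and the dual flow}

In two dimensions the density $\rho=\int f\,dv$ satisfies $\|E\|_\infty\le C\|\rho\|_\infty^{1/2}$. Transport of the bound \eqref{data} gives $\|\rho(t)\|_\infty\le C(1+\int_0^t\|E\|_\infty)^2$. Gr\"onwall's lemma bounds both quantities on finite intervals. Global existence and smoothness of $E$ then follow from the classical theory \cite{UO}.

On a finite interval, the characteristic flow changes velocities by a bounded amount and has bounded derivatives of every positive order. Composition with it is thus bounded for each norm $\|\cdot\|_{n,q}$. It is also an isometry from $L^2(f_t)$ to $L^2(f_s)$. In particular \eqref{data} propagates.

We may write
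\[
\B_t\psi(x)=-\int K(x'-x)\cdot\nabla_vf_t(z')\,\psi(z')\,dz'.
\]
Since $K\in L^1$, this gives $\|\B_t\psi\|_n\le C\|\psi\|_{n,q}$. Since also $\int|\nabla_v\log f|^2f\,dv$ and $\rho$ are bounded, Young's inequality shows that $\B_t$ is bounded on $L^2(f_t)$. By Duhamel's formula, $U_{s,t}$ is bounded in all these norms. Hence \eqref{hyp} holds for every fixed $T$.

\subsection*{Proof of Lemma~\ref{lem:g}}

Let $J\subset[0,T]$ be an interval of length at most $1$. Let $X(s),X'(s)$ be the positions of two characteristics, parametrized by their states $z,z'$ at the start of $J$. Put
\[
I_b(z,z')=\int_J\frac{\mathbf 1_{|X(s)-X'(s)|\le b}}{|X(s)-X'(s)|}\,ds .
\]
We claim that
\begin{equation}\label{Ib}
\big\|\la v\ra^n\la v'\ra^nI_b\big\|_{L^2(f\otimes f)}\le C_nb^{1/2}.
\end{equation}
After subdividing $J$ into boundedly many pieces, we may assume that $|J|^2\|\nabla E\|_\infty$ is small. Fix $s,s'\in J$ and use the states at time $s$ as variables. The lifted map $v'\mapsto X'(s')$ is then bi-Lipschitz, with constants $\frac12|s-s'|$ and $2|s-s'|$. Consequently, the velocities $v'$ in a unit square for which $|X(s')-X'(s')|\le a$ have measure at most $C\min(1,a^2/|s-s'|^2)$.

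Summing over unit squares with the exponential weight, we see that the set where the distance is at most $a$ at both times has weighted measure at most
\[
C_na^2\min\big(1,a^2/|s-s'|^2\big).
\]
Integrating in $s$ and $s'$, the time spent within distance $a$ has weighted $L^2$ norm at most $C_na^{3/2}$. Dividing by $a$ and summing over dyadic $a\le b$ proves \eqref{Ib}.

Write $g=\gamma\,f\otimes f$. Formula \eqref{defg} is Duhamel's formula for the following equation along pairs of characteristics:
\[
\frac d{dt}\gamma=-V_f(z,z')-V_f(z',z)+\mathcal C_t\gamma,\qquad \gamma|_{t=0}=0 .
\]
Here $\mathcal C_t$ is the adjoint of $\B^{(1)}+\B^{(2)}$ in $L^2(f_t\otimes f_t)$, and it is bounded. The estimates below may be made with $K_{>b}$ in the source, and they are uniform in $b$.

We have $|V_f|\le C\la v\ra^q/|x-x'|$. By \eqref{Ib} with $b=1$, the integral of the source over $J$ is bounded in $L^2(f\otimes f)$. By Gr\"onwall's lemma, the solution generated by the source on $J$ is bounded by $C$ during $J$. Afterwards it evolves by the adjoint of $U\otimes U$, whose norm is at most $\Lambda^2$. Summing over at most $\Lambda$ unit intervals gives $\|\gamma_t\|_{L^2(f\otimes f)}\le C\Lambda^3$.

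Finally, the equation shows that the supremum of $|\gamma|$ along a pair of characteristics during $J$ has $L^2(f\otimes f)$ norm at most $C\Lambda^3$. By the Cauchy--Schwarz inequality and \eqref{Ib}, the interval $J$ contributes at most $C_n\Lambda^3b^{1/2}$ to the integral in the lemma. Summing over the intervals completes the proof. \qed

\end{document}
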